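\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\re}{Re}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\crit}{\mathcal A}

\begin{document}

\title[Points in a rational orbit]{Counting points in a rational orbit of a semisimple group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected semisimple group over a number field $K$, and $H$ a proper
connected semisimple subgroup with finite centraliser. We show that the number of
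points of height at most $T$ in a $G(K)$-orbit on $H\backslash G$ is asymptotic to
$cT^a(\log T)^{b-1}$ with $c>0$, without assuming that the number of orbits is finite
or that $H$ is maximal. We compute $a$ and $b$; the latter is rational, but not always
an integer. This answers a question of Gorodnik and Oh. From it we obtain the order of
growth predicted by Loughran and Smeets for the family of $H$-torsors
$G\to H\backslash G$.
\end{abstract}

\maketitle

\section{Introduction}
Counting rational points of bounded height is a basic problem in Diophantine geometry,
and homogeneous spaces provide many of the cases in which it can be solved. For a
semisimple group itself, asymptotic formulas are proved in \cite{GMO}, \cite{STT}. For
a quotient $U=H\backslash G$ of semisimple groups over a number field $K$ there is a new
difficulty, as $U(K)$ usually breaks up into infinitely many $G(K)$-orbits.
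Gorodnik and Oh \cite{GO} counted the points in an orbit when $H$ is a maximal connected
subgroup and there are only finitely many orbits. They showed that the count is
asymptotic to an adelic volume, found the order of magnitude of this volume, and found
its asymptotic behaviour when $G$ is simply connected. In \cite[\S1.2]{GO} they single
out finiteness as their least satisfactory hypothesis, and state their belief that the
comparison with the volume holds without it. Certain non-maximal diagonal subgroups
are treated in \cite{GTT}, and, under a cohomological condition, in \cite{Y}. The recent
preprint \cite{Man} counts all the orbits together on certain spherical spaces.

To count the points in one orbit is to count the fibres of $G\to U$ that have a rational
point. Questions of this kind go back to Serre \cite{S1}, and for the everywhere locally
soluble fibres of a general family the order of growth is predicted in \cite{LS},
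\cite{LRS}. Among the known cases, see \cite{L}, \cite{LTT} for algebraic Brauer classes
on anisotropic tori and on adjoint groups, and \cite{CKR}, \cite{LRS} for families built
from diagonal conics. For the family of all plane conics over $\Q$, an asymptotic formula
was recently proved by Gamburd, Ghosh, Sarnak and Whang \cite{GGSW}; this is the case
$G=PGL_3$, $H=SO_3$ of our problem.

Here we count the points in an orbit for every connected semisimple $H$ with finite
centraliser, over every number field. We describe the local orbits near the boundary of
$U$ by Frobenius conditions, and from this we find the asymptotic behaviour of the adelic
volume (Propositions \ref{local}, \ref{volume}). We then show that the count is
asymptotic to the volume for all balanced heights (Theorem \ref{balanced}). When $H$ is
maximal every height is balanced, so this answers the question of Gorodnik and Oh.
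For other heights the comparison with the volume can fail, but the count is still
asymptotic to
$$cT^a(\log T)^{b-1}$$
with $c>0$, where $b$ is an explicit sum of Galois-theoretic densities
(Theorems \ref{general}, \ref{projective}). For anticanonical heights, $b$ is the exponent
predicted in \cite{LS}, \cite{LRS} (Theorem \ref{families}). We close with some remarks
and examples.

Our dynamical input is the equidistribution theorem of \cite{GO}, and we pass from
equidistribution to counting as in \cite{DRS}, \cite{EM}, \cite{GO}. In computing the
volume we combine the height integrals of \cite{CT} with the use of transversal
reduction in \cite{LS}, and with the description of automorphic characters by Brauer
classes in \cite{LTT}. The distinction between balanced heights and those for which one
must sum over the fibres of a map comes from \cite{GTT}, \cite{HTT}.

\section{Preliminaries}
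In this section we define the heights and the exponents, and we state three theorems
that we will use. Fix a number field $K$, with discriminant $d_K$ and adele ring $\A$.
We write $|\cdot|_v$ for the module of $K_v$; for finite $v$, we write $\OO_v$ for the
ring of integers, $\F_v$ for the residue field, and $q=\#\F_v$. For standard facts on
algebraic groups and Galois cohomology we refer to \cite{PR}, \cite{S2}.

Let $G$ be a connected semisimple $K$-group, and let $H\ne G$ be a connected semisimple
$K$-subgroup whose centraliser in $G$ is finite. Then $U=H\backslash G$ is affine; let
$d$ be its dimension and $x_0$ its base point. By a \emph{good compactification} we mean
a smooth projective $G$-variety $X$ containing $U$ as a dense open orbit, so that
$X\smallsetminus U$ is a strict normal crossings divisor. We write $D_\alpha$ for the
$K$-irreducible components of this divisor. By equivariant resolution of singularities,
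any finite set of equivariant maps from $U$ to projective $G$-varieties extends to some
good compactification. Let $\omega$ be a non-zero invariant $d$-form on $U$, and write
its divisor on $X$ as $-\sum_\alpha\kappa_\alpha D_\alpha$.

Let $s_\alpha$ be the canonical section of $\OO(D_\alpha)$. Give this line bundle
$v$-adic metrics that are continuous, locally constant for finite $v$, and induced by a
model for almost all $v$. For real numbers $m_\alpha$, a \emph{height of type
$(m_\alpha)$} is a function $h=\prod_vh_v$ on $U(\A)$ with
$$h_v=u_v\prod_\alpha\|s_\alpha\|_v^{-m_\alpha},$$
where $u_v$ is a positive continuous function on $X(K_v)$, locally constant for finite
$v$, and equal to 1 for almost all $v$. Products and real powers of heights are heights.
We call $h$ \emph{positive} if all $m_\alpha>0$; then the sets $\{h\le T\}$ are compact.
A positive height remains one on any good compactification dominating $X$. Likewise it
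restricts to a positive height on $H\backslash M$ for any connected semisimple
$K$-subgroup $M\supsetneq H$, as $H\backslash M$ is closed in $U$.

Each $D_\alpha$ is $G$-stable, so $h_v(xg)/h_v(x)$ extends to a positive continuous
function on $X(K_v)\times G(K_v)$. It is locally constant for finite $v$, and for almost
all $v$ it is 1 when $g\in G(\OO_v)$. Hence $h$ is invariant under a compact open
subgroup $W$ of the finite adelic points of $G$, and, uniformly in $x$,
\begin{equation}\label{unif}
\begin{aligned}
&h(xg)\asymp h(x)\ \text{ for $g$ in a compact subset of $G(\A)$},\\
&h(xg)/h(x)\to1\ \text{ as $g\to1$}.
\end{aligned}
\end{equation}
Also, for $\gamma\in G(K)$, the function $x\mapsto h(x\gamma)$ is a height of the same
type as $h$. Our object of study is
$$N_h(T)=\#\{x\in x_0G(K):\ h(x)\le T\}.$$

The orbit $\Omega_v=x_0G(K_v)$ is open and closed in $U(K_v)$. By Lang's theorem,
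$U(\OO_v)=x_0G(\OO_v)$ for almost all $v$, so $\Omega=H(\A)\backslash G(\A)$ is the
restricted product of the $\Omega_v$. We give $G(\A)$ and $H(\A)$ their Tamagawa measures,
with Tamagawa numbers $\tau(G)$, $\tau(H)$. The quotient measure on $\Omega$ is
$\mu=|d_K|^{-d/2}\prod_v|\omega|_v$.

For a connected semisimple $K$-group $L$ with simply connected cover $\widetilde L$, let
$L^+$ be the image of $\widetilde L(\A)$ in $L(\A)$. It contains all commutators and the
identity component of $L(\A)$. So $G_W=G(K)G^+W$ is an open normal subgroup of $G(\A)$,
and it has finite index since $\tau(G)<\infty$. Let $\Xi$ be the group of characters of
the finite abelian group $G(\A)/H(\A)G_W$. We regard $\chi=\prod_v\chi_v\in\Xi$ as a
function on $\Omega$, and $\chi_v$ as a function on $\Omega_v$. Set
$$w=\frac{\tau(H)}{\tau(G)}\sum_{\chi\in\Xi}\chi
=\frac{\tau(H)\,\#\Xi}{\tau(G)}\,\mathbf 1_{x_0G_W},\qquad
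V_h(T)=\int_{h\le T}w\,d\mu.$$
Thus $V_h(T)$ is the volume of the height ball in $x_0G_W$, normalised by the probability
measures on $G(K)\backslash G_W$ and $H(K)\backslash(H(\A)\cap G_W)$. This is the volume
in the question of Gorodnik and Oh.

Now we define the exponents. Choose a smooth projective $G$-variety $Y$ containing $G$
(with right translation) as a dense open orbit, so that $Y\smallsetminus G$ is a strict
normal crossings divisor and $g\mapsto x_0g$ extends to $\pi:Y\to X$. Let $\Gamma_\alpha$
be the disjoint union of the components of multiplicity 1 in $\pi^*D_\alpha$ that map onto
$D_\alpha$. Choose a dense open $D_\alpha^\circ\subset D_\alpha$, meeting no other
$D_{\alpha'}$, with the following property: each intersection of one or more components
of $Y\smallsetminus G$, at least one of which lies in $\pi^{-1}(D_\alpha)$, is smooth
(possibly empty) over $D_\alpha^\circ$. This is possible by generic smoothness. Over
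$D_\alpha^\circ$, the Stein factorisation of $\Gamma_\alpha\to D_\alpha$ gives a finite
\'etale cover $E_\alpha\to D_\alpha^\circ$. Let $\delta_\alpha$ be the proportion of the
elements of its monodromy group that fix a point of a geometric fibre. This is the
invariant attached to $\pi$ and $D_\alpha$ in \cite{LS}. For $h$ positive of type
$(m_\alpha)$, set
$$a=a(h)=\max_\alpha\frac{\kappa_\alpha}{m_\alpha},\qquad
\crit=\{\alpha:\ \kappa_\alpha=am_\alpha\},\qquad
b=b(h)=\sum_{\alpha\in\crit}\delta_\alpha.$$

We use the following three results.

\smallskip
(A) \emph{The Chebotarev theorem} (see \cite[Ch.~9]{S3}). Let $D$ be a smooth
$K$-irreducible variety of dimension $r$, and $\varphi$ a class function on the group of a
finite \'etale Galois cover of $D$. There is a class function $\theta$ on the group of a
finite Galois extension of $K$, with the same mean as $\varphi$, so that for almost all $v$,
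$$\sum_{\bar x\in D(\F_v)}\varphi(\Frob_{\bar x})=\theta(\Frob_v)q^r+O(q^{r-1/2}).$$

(B) \emph{Delange's Tauberian theorem} \cite{D}. Let $\nu$ be non-decreasing on
$(0,\infty)$ and zero near $0$, and let $a,b>0$. Suppose that for $\re s>a$ the integral
$\int T^{-s}d\nu(T)$ converges and equals a finite sum
$$(s-a)^{-b}f(s)+\sum_j(s-a)^{-b_j}f_j(s),$$
where $f,f_j$ are holomorphic on $\re s\ge a$, $f(a)\ne0$, and $\re b_j<b$. Then
$$\nu(T)\sim\frac{f(a)}{a\,\Gamma(b)}\,T^a(\log T)^{b-1}.$$

(C) \emph{Limits of adelic periods} \cite[Theorem 1.7]{GO}. Let $L_i$ be
$G(K)$-conjugates of $H$, let $u_i\in G^+$, and let $\nu_i$ be the homogeneous probability
measure on $G(K)\backslash G(K)L_i^+u_i$. Then a subsequence converges weakly to a
probability measure $\nu$. Along any such subsequence there are a connected $K$-subgroup
$L$ of $G$ and elements $\gamma_i'\in G(K)$, $l_i\in L_i^+$ so that
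$\gamma_i'L_i\gamma_i'^{-1}\subset L$ for large $i$, and $\gamma_i'l_iu_i$ converges to
some $u\in G^+$. On $W$-invariant functions in $C_c(G(K)\backslash G_W)$, the measure
$\nu$ agrees with the homogeneous probability measure on $G(K)\backslash G(K)L_0u$, where
$L_0$ is a subgroup of finite index in $L(\A)$ containing $L(K)L^+$.

\smallskip
The hypotheses of \cite[Theorem 1.7]{GO} hold in (C) because the $L_i$ have finite
centralisers, and all of them split at any place where $H$ splits. That theorem involves
neither maximality nor the number of orbits.

\section{Points of bounded height in a rational orbit}
Let $\M$ be the set of connected $K$-subgroups $M$ with $H\subset M\subsetneq G$.
We begin with three lemmas.

\begin{lem}\label{overgroups}
The set $\M$ is finite. Each $M\in\M$ is semisimple and has finite index in its normaliser.
\end{lem}

\begin{proof}
We work over $\overline K$. If $M$ is not reductive then it lies in a proper parabolic
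subgroup; so $H$ lies in a Levi factor, whose centre is infinite. This is impossible, so
$M$ is reductive. The centre of $M$ centralises $H$, and so $M$ is semisimple.
The tangent space to the fixed locus of $H$ on $M\backslash G$, at any of its points, is a
quotient of $\operatorname{Lie}(G)^H=0$. So this locus is finite. Hence $M$ has finite
index in its normaliser, and only finitely many conjugates of $M$ contain $H$. Finally, $G$
has finitely many conjugacy classes of connected semisimple subgroups \cite{R}.
\end{proof}

\begin{lem}\label{positive}
For each $\alpha$ we have $\kappa_\alpha\ge1$ and $\delta_\alpha>0$. Thus $a(h)>0$ and
$b(h)>0$ for every positive height $h$.
\end{lem}

\begin{proof}
The vector fields given by $\mathfrak g=\operatorname{Lie}(G)$ are tangent to $D_\alpha$.
So for $\xi\in\bigwedge^d\mathfrak g$, the function $f_\xi=\omega(\xi)$ has order at least
$1-\kappa_\alpha$ along $D_\alpha$. The Killing form of $\mathfrak g$ is non-degenerate on
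$\operatorname{Lie}(H)$, so the quadratic form it induces on $(\bigwedge^d\mathfrak g)^*$ is
non-zero on the functional $\xi\mapsto f_\xi(x)$. By invariance, its value does not depend
on $x$. Thus a quadratic form in the $f_\xi$ is a non-zero constant, which forces
$\kappa_\alpha\ge1$.

Let $F$ be an algebraic closure of $K(D_\alpha)$. The local ring of $X$ at the generic
point of $D_\alpha$ embeds in $F[[t]]$, with a uniformiser mapping to $t$. This gives
$x\in U(F((t)))$. By Steinberg's theorem $H^1(F((t)),H)$ is trivial, so $x$ lifts to
$G(F((t)))$, and the lift extends to $y\in Y(F[[t]])$. The intersection number of $y$ with
$\pi^*D_\alpha$ is 1. So the closed point of $y$ lies on a component of multiplicity 1,
and it maps to the generic point of $D_\alpha$. Hence $E_\alpha$ is not empty, and the
identity of the monodromy group has a fixed point.
\end{proof}

\begin{lem}\label{brauer}
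For $\chi\in\Xi$ there is $\beta\in\Br G$, trivial over $\overline K$, so that
$\chi_v(g)=\exp(2\pi i\inv_v\beta(g))$ for all $v$ and all $g\in G(K_v)$.
\end{lem}

\begin{proof}
Let $Z$ be the kernel of $\widetilde G\to G$, and let $P$ be the restricted product of the
groups $H^1(K_v,Z)$. The coboundary $\partial:G(\A)\to P$ is a continuous homomorphism with
kernel $G^+$. Say $\partial g$ comes from a class in $H^1(K,Z)$. The image of this class in
$H^1(K,\widetilde G)$ is everywhere locally trivial, and so trivial by the Hasse principle;
hence $g\in G(K)G^+$. By Poitou--Tate duality, the image $P_0$ of $H^1(K,Z)$ in $P$ is
closed, and every character of $P/P_0$ is given by pairing with some
$\eta\in H^1(K,\operatorname{Hom}(Z,\mathbb G_m))$.

Thus $G(\A)/G(K)G^+$ is a locally compact abelian group that injects continuously into
$P/P_0$. It is compact, having finite Haar measure. So $\chi$ extends to a character of
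$P/P_0$, given by some $\eta$. We take $\beta$ to be the cup product of $\eta$ with the
class of the $Z$-torsor $\widetilde G\to G$.
\end{proof}

Fix $\beta$ as in Lemma \ref{brauer} for each $\chi$, with $\beta=0$ for $\chi=1$. Since
$\beta$ is trivial over $\overline K$, its residue along a component $\Gamma$ of
$\Gamma_\alpha$ comes from $H^1(K_\Gamma,\Q/\Z)$, where $K_\Gamma$ is the field of constants
of $\Gamma$. So these residues come from a character $\psi_\chi$, of finite order, of the
fundamental group of each component of $E_\alpha$. Let $\Pi_\alpha$ be the group of a finite
\'etale Galois cover of $D_\alpha^\circ$ that splits $E_\alpha$ and trivialises all the
$\psi_\chi$. For each point $e$ of the geometric fibre of $E_\alpha$, we get a character
$\psi_{\chi,e}$ of the stabiliser of $e$ in $\Pi_\alpha$. For $\sigma\in\Pi_\alpha$, let
$\varphi_{\alpha,\chi}(\sigma)$ be the average of $\psi_{\chi,e}(\sigma)$ over the points $e$
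fixed by $\sigma$, and let it be $0$ if there are none. This is a class function,
$|\varphi_{\alpha,\chi}|\le\varphi_{\alpha,1}$, and $\varphi_{\alpha,1}$ has mean
$\delta_\alpha$.

Fix a positive height $h$. Let $S$ be a large finite set of places containing the infinite
ones. We take $S$ so that the varieties, maps, covers and classes above extend over the
$S$-integers with the properties stated, and so that for $v\notin S$ the local height $h_v$
is given by the model and $G(\OO_v)\subset W$. For $v\notin S$, a point $x\in U(K_v)$ extends
to $X(\OO_v)$; write $\bar x$ for its reduction and $j_\alpha(x)$ for its intersection number
with $D_\alpha$. We say $x$ is \emph{$\alpha$-transversal} if
$\bar x\in D_\alpha^\circ(\F_v)$ and $j_\alpha(x)=1$.

\begin{prop}\label{local}
Suppose $S$ is large enough, $v\notin S$, and $x\in U(K_v)$ is $\alpha$-transversal. Then
$x\in\Omega_v$ if and only if $\varphi_{\alpha,1}(\Frob_{\bar x})=1$, and in this case
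$\chi_v(x)=\varphi_{\alpha,\chi}(\Frob_{\bar x})$ for all $\chi\in\Xi$.
\end{prop}

\begin{proof}
First suppose $x=x_0g$ with $g\in G(K_v)$. Then $g$ extends to $y\in Y(\OO_v)$, whose
intersection number with $\pi^*D_\alpha$ is 1. So $\bar y$ lies on a component of
multiplicity 1, which dominates $D_\alpha$ by the choice of $D_\alpha^\circ$. Hence $\bar x$
lifts to $E_\alpha(\F_v)$, meaning that $\Frob_{\bar x}$ has a fixed point.

Now take any $e\in E_\alpha(\F_v)$ above $\bar x$. The fibre of $\Gamma_\alpha$ over $e$ is a
smooth, projective, geometrically connected $\F_v$-variety, contained in one component
$\Gamma$ of $Y\smallsetminus G$. By the choice of $D_\alpha^\circ$, the other components of
$Y\smallsetminus G$ meet this fibre in proper closed subsets. These varieties and subsets lie
in a bounded family. So for $S$ large, the Lang--Weil estimate gives an $\F_v$-point $\bar y$
of the fibre that lies on no other component. At $\bar y$, a local equation of $D_\alpha$
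pulls back to a local equation of $\Gamma$, and $\Gamma\to D_\alpha$ is smooth. Hence $\pi$ is
smooth at $\bar y$, and Hensel's lemma gives $y\in Y(\OO_v)$ reducing to $\bar y$ with
$\pi(y)=x$.

The point $y$ has intersection number 1 with $\Gamma$, and it meets no other boundary
component. So its generic point is some $g\in G(K_v)$, and $x=x_0g\in\Omega_v$. By the
functoriality of residues \cite[\S3.7]{CS}, the residue of $\beta(g)\in\Br K_v$ is the
pull-back to $\bar y$ of the residue of $\beta$ along $\Gamma$. We normalise residues so that
$\inv_v$ is the value of the residue at Frobenius. Then Lemma \ref{brauer} gives
$\chi_v(x)=\chi_v(g)=\psi_\chi(\Frob_e)$. This holds for every $e$ above $\bar x$, and
averaging over $e$ completes the proof.
\end{proof}

For $\chi\in\Xi$, set $I(s,\chi)=\int_\Omega\chi h^{-s}d\mu$.

\begin{prop}\label{volume}
Let $h$ be a positive height, $a=a(h)$, $b=b(h)$. The limit
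$$C_h=\frac{\tau(H)}{\tau(G)\,a\,\Gamma(b)}\
\lim_{s\to a^+}(s-a)^b\sum_{\chi\in\Xi}I(s,\chi)$$
exists and is positive. As $T\to\infty$ we have
$$V_h(T)\sim C_hT^a(\log T)^{b-1},\qquad \mu(h\le T)\asymp T^a(\log T)^{b-1}.$$
\end{prop}

\begin{proof}
Write $I_v(s,\chi)=\int_{\Omega_v}\chi_vh_v^{-s}|\omega|_v$. Take $\epsilon>0$ small, and
suppose $\re s\ge a-\epsilon$. In local coordinates on $X(K_v)$, with $t_\alpha$ an equation of
$D_\alpha$, the integrand is $O(\prod_\alpha|t_\alpha|_v^{m_\alpha\re s-\kappa_\alpha})$. Since
$\kappa_\alpha\le am_\alpha$, the exponents exceed $-1$. So every $I_v(s,\chi)$ converges
absolutely, and is holomorphic for $\re s>a-\epsilon$.

Say $v\notin S$. The points with all $j_\alpha=0$ form $x_0G(\OO_v)$, where $h_v=\chi_v=1$.
As $G$ and $H$ are semisimple, they contribute
$$q^{-d}\,\#G(\F_v)/\#H(\F_v)=1+O(q^{-2}).$$
In general $h_v(x)=q^{\sum j_\alpha m_\alpha}$, and $|\omega|_v$ is
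$q^{\sum j_\alpha\kappa_\alpha}$ times the canonical measure on $X(\OO_v)$, which gives mass
$q^{-d}$ to each residue class. The points with given $(j_\alpha)$ have canonical measure
$O(q^{-\sum j_\alpha})$, so they contribute
$$O\Big(\prod_\alpha q^{\,j_\alpha(\kappa_\alpha-1-m_\alpha\re s)}\Big).$$
For $\epsilon$ small, the total from $\sum j_\alpha\ge2$ is therefore $O(q^{-1-\epsilon})$.
The same bound holds for the points with $\sum j_\alpha=1$ that reduce into $D_\alpha$ with
$\alpha\notin\crit$. It also holds for those that reduce into
$D_\alpha\smallsetminus D_\alpha^\circ$, which has only $O(q^{d-2})$ points over $\F_v$.

This leaves the $\alpha$-transversal points with $\alpha\in\crit$. Those above a given
$\bar x$ have canonical measure $q^{-d}(1-q^{-1})$. So Proposition \ref{local} and (A) give
\begin{equation}\label{euler}
I_v(s,\chi)=1+\sum_{\alpha\in\crit}\theta_{\alpha,\chi}(\Frob_v)\,q^{-1-m_\alpha(s-a)}
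+O(q^{-1-\epsilon}),
\end{equation}
where $\theta_{\alpha,\chi}$ has the same mean as $\varphi_{\alpha,\chi}$. In particular
$I(s,\chi)=|d_K|^{-d/2}\prod_vI_v(s,\chi)$ converges absolutely for $\re s>a$.

Expand $\theta_{\alpha,\chi}=\sum_\varrho c_{\alpha,\varrho}\varrho$ in irreducible
characters. By \eqref{euler}, $I(s,\chi)$ is the product of
$$\prod_{\alpha\in\crit}\prod_\varrho L^S\big(1+m_\alpha(s-a),\varrho\big)^{c_{\alpha,\varrho}}$$
with an Euler product that converges absolutely for $\re s>a-\epsilon$. The partial Artin
$L$-functions $L^S(z,\varrho)$ are holomorphic and non-zero on $\re z\ge1$, apart from the
simple pole at $z=1$ when $\varrho=1$. Hence
$$I(s,\chi)=(s-a)^{-b_\chi}f_\chi(s),$$
where $f_\chi$ is holomorphic on $\re s\ge a$, and $b_\chi$ is the sum over $\alpha\in\crit$
of the means of the $\varphi_{\alpha,\chi}$. We have $b_1=b$, and $f_1(a)\ne0$ since every
$I_v(a,1)$ is positive. So (B) gives the assertion on $\mu(h\le T)$.

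Since $|b_\chi|\le b$, either $b_\chi=b$ or $\re b_\chi<b$. So the limit defining $C_h$
exists, and the assertion on $V_h$ follows from (B) once we know that $C_h>0$. Let $\Xi_0$ be
the subgroup of those $\chi$ for which $\chi_v=1$ at all $\alpha$-transversal points of
$\Omega_v$, for all $\alpha\in\crit$ and $v\notin S$. If $\chi\notin\Xi_0$, then
Proposition \ref{local} shows that $\varphi_{\alpha,\chi}\ne\varphi_{\alpha,1}$ for some
$\alpha\in\crit$. Then $\re b_\chi<b$, and $\chi$ does not contribute to the limit. Set
$$\Omega_v^0=\{x\in\Omega_v:\ \chi_v(x)=1\text{ for all }\chi\in\Xi_0\}.$$
This is an open neighbourhood of $x_0$. For $v\notin S$ it contains all the points that gave
the main terms of \eqref{euler}, so
$\int_{\Omega_v^0}h_v^{-s}|\omega|_v=I_v(s,1)+O(q^{-1-\epsilon})$. The function
$\sum_{\chi\in\Xi_0}\chi$ is non-negative, and equals $\#\Xi_0$ on
$\Omega\cap\prod_v\Omega_v^0$. So for real $s\in(a,a+1]$,
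$$\sum_{\chi\in\Xi_0}I(s,\chi)\gg\prod_v\int_{\Omega_v^0}h_v^{-s}|\omega|_v
\gg I(s,1)\gg(s-a)^{-b}.$$
Thus $C_h>0$.
\end{proof}

Proposition \ref{volume} shows that $a(h)$ and $b(h)$ depend only on the function $h$ on
$\Omega$, and not on $X$ or $Y$.

For $M\in\M$, the variety $M\backslash G$ is affine by Lemma \ref{overgroups}. Choose an
equivariant closed embedding of it in a representation of $G$, and let $z_1,\dots,z_r$ be
the coordinates, regarded as functions on $U$. Set
$$k_M(x)=\prod_v\max(1,|z_1(x_v)|_v,\dots,|z_r(x_v)|_v).$$
As a function on $M(\A)\backslash G(\A)$ this is continuous, and the sets $\{k_M\le R\}$ are
compact. From now on we take $X$ so that $(1:z_1:\dots:z_r)$ extends to a morphism
$X\to\PP^r$ for each $M\in\M$. Then $k_M$ is a height of type $(e^M_\alpha)$ with
$e_\alpha^M\ge0$, and $e_\alpha^M>0$ exactly when some regular function on $M\backslash G$ has
a pole along $D_\alpha$. We call a positive height $h$ \emph{balanced} if for every $M\in\M$
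there is $\alpha\in\crit$ with $e^M_\alpha>0$. For $M=H$ the embedding is a closed embedding
of $U$, so all $e_\alpha^H$ are positive. Hence when $H$ is a maximal connected $K$-subgroup,
every positive height is balanced.

Let $f\ge0$ be a $W$-invariant function in $C_c(G(K)\backslash G_W)$ with $\int f\,dg=1$,
extended by $0$ to $G(K)\backslash G(\A)$. Define a bounded function on $\Omega$ by
$$P_f(x_0g)=\int_{H(K)\backslash H(\A)}f(lg)\,dl.$$

\begin{prop}\label{periods}
For each $\epsilon>0$ there is $R$ so that $|P_f(x)-w(x)|<\epsilon$ whenever $x\in\Omega$ and
$k_M(x)>R$ for all $M\in\M$.
\end{prop}

\begin{proof}
Both functions vanish outside $x_0G_W$. So take $g_i\in G_W$ with $k_M(x_0g_i)\to\infty$ for
all $M\in\M$; we must show that $P_f(x_0g_i)\to\tau(H)\#\Xi/\tau(G)$. Put
$H_W=H(\A)\cap G_W$. For $l\in H_W$, set
$$J_i(l)=\int_{\widetilde H(K)\backslash\widetilde H(\A)}f(nlg_i)\,dn,$$
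with $dn$ the invariant probability measure. Then $J_i$ is left $H(K)$-invariant, and by the
uniqueness of the invariant measure on $H(K)\backslash H_W$,
$$P_f(x_0g_i)=\int_{H(K)\backslash H_W}J_i(l)\,dl.$$
We claim that for each $l$, $J_i(l)$ tends to the mean of $f$ on $G(K)\backslash G_W$, which
is $[G(\A):G_W]/\tau(G)$. Since $H(K)\backslash H_W$ has volume $\tau(H)/[H(\A)G_W:G_W]$, the
proposition then follows by dominated convergence.

Write $lg_i=\gamma_iu_iw_i$ with $\gamma_i\in G(K)$, $u_i\in G^+$, $w_i\in W$, and set
$L_i=\gamma_i^{-1}H\gamma_i$. Then $J_i(l)=\nu_i(f)$, with $\nu_i$ as in (C). It is enough to
prove the claim along subsequences on which $\nu_i$ converges. Take $\nu$, $L$, $\gamma_i'$,
$l_i$ as in (C).

Suppose $L\ne G$. With $\rho_i=\gamma_i'\gamma_i^{-1}$ we have $\rho_i^{-1}L\rho_i\in\M$ for
large $i$. By Lemma \ref{overgroups}, we can pass to a subsequence on which this is a fixed
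group $M$. Then the $\rho_i$ lie in one coset of the $K$-points of the normaliser of $M$. So by
the same lemma we can assume $\rho_i\in\rho M(K)$ with $\rho$ fixed. Now
$$\gamma_i'l_iu_i=\rho_i\,(\gamma_il_i\gamma_i^{-1})\,l\,g_iw_i^{-1}\in\rho M(\A)g_iw_i^{-1}.$$
The left side converges and $W$ is compact, so $k_M(x_0g_i)$ is bounded, a contradiction.

Thus $L=G$. So on $W$-invariant functions in $C_c(G(K)\backslash G_W)$, the measure $\nu$
agrees with a $G^+$-invariant measure on $G(K)\backslash G_W$, which has mass 1 because $\nu$
does. The average of this measure over $W$ is invariant under the open subgroup $G^+W$, which
acts transitively on $G(K)\backslash G_W$. Hence the average is the Haar probability measure,
and $\nu(f)$ is the mean of $f$.
\end{proof}

We can now compare the number of points with the volume.

\begin{thm}\label{balanced}
Let $h$ be a positive height, $a=a(h)$, $b=b(h)$. Then $N_h(T)\ll T^a(\log T)^{b-1}$. If $h$
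is balanced, and in particular if $H$ is a maximal connected $K$-subgroup of $G$, then
$$N_h(T)\sim V_h(T)\sim C_hT^a(\log T)^{b-1}.$$
\end{thm}

\begin{proof}
Take $\epsilon>0$. By \eqref{unif} there is a compact neighbourhood $B=BW$ of 1 in $G_W$ so that
$e^{-\epsilon}\le h(xg)/h(x)\le e^\epsilon$ for all $g\in B$ and all $x$. Choose $f$ as above,
supported on the image of $B$. Set
$$F_T(g)=\#\{x\in x_0G(K):\ h(xg)\le T\}.$$
On the support of $f$ we have $F_{e^{-\epsilon}T}\le N_h(T)\le F_{e^\epsilon T}$. Unfolding the
sum over $H(K)\backslash G(K)$ gives $\int F_Tf\,dg=\int_{h\le T}P_f\,d\mu$. Hence
\begin{equation}\label{sandwich}
\int_{h\le e^{-\epsilon}T}P_f\,d\mu\ \le\ N_h(T)\ \le\ \int_{h\le e^{\epsilon}T}P_f\,d\mu .
\end{equation}
As $P_f$ is bounded, Proposition \ref{volume} gives the upper bound.

Now suppose $h$ is balanced, and take $M\in\M$. The positive height $hk_M$ has type
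$(m_\alpha+e_\alpha^M)$. So either $a(hk_M)<a$, or $a(hk_M)=a$ and $b(hk_M)$ is the sum of
$\delta_\alpha$ over the proper subset $\{\alpha\in\crit:\ e_\alpha^M=0\}$ of $\crit$. In the
second case $b(hk_M)<b$ by Lemma \ref{positive}. So for fixed $R$, Proposition \ref{volume} gives
$$\mu(h\le T,\ k_M\le R)\le\mu(hk_M\le RT)=o\big(T^a(\log T)^{b-1}\big).$$
Since $\M$ is finite and $P_f-w$ is bounded, Propositions \ref{volume} and \ref{periods} now
show that $\int_{h\le T}P_f\,d\mu\sim V_h(T)$. By \eqref{sandwich}, all limit points of
$N_h(T)/V_h(T)$ lie in $[e^{-a\epsilon},e^{a\epsilon}]$. We let $\epsilon\to0$.
\end{proof}

\begin{thm}\label{general}
Let $G$ be a connected semisimple group over a number field $K$, and let $H\ne G$ be a connected
semisimple $K$-subgroup with finite centraliser. For every positive height $h$ on
$H\backslash G$, of type $(m_\alpha)$, there is $c>0$ so that
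$$N_h(T)\sim c\,T^a(\log T)^{b-1},\qquad
a=\max_\alpha\frac{\kappa_\alpha}{m_\alpha},\qquad
b=\sum_{\kappa_\alpha=am_\alpha}\delta_\alpha .$$
\end{thm}

\begin{proof}
We use induction on $\dim G$. By Theorem \ref{balanced} we can assume that $h$ is not balanced.
So there is $M\in\M$ with $e_\alpha^M=0$ for all $\alpha\in\crit$; necessarily $M\ne H$. Write
$k=k_M$ and $\Phi(T)=T^a(\log T)^{b-1}$.

For small $t>0$, the height $hk^{-t}$ is positive and has the same $a$, $\crit$ and $b$ as $h$.
If $h(x)\le T$ and $k(x)>R$, then $hk^{-t}(x)\le TR^{-t}$. So by Proposition \ref{volume} and the
upper bound in Theorem \ref{balanced}, there is $C$ independent of $R$ with
\begin{equation}\label{tail}
\limsup_{T\to\infty}
\frac{\mu(h\le T,\ k>R)+\#\{x\in x_0G(K):\ h(x)\le T,\ k(x)>R\}}{\Phi(T)}\le CR^{-at}.
\end{equation}

We first show that the restriction of $h$ to $H\backslash M$ also has exponents $a,b$. By
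\eqref{tail} and Proposition \ref{volume}, we can fix $R$ so that
$\mu(h\le T,\ k\le R)\asymp\Phi(T)$. With $\mu_M$ the quotient measure on
$H(\A)\backslash M(\A)$, we have
\begin{equation}\label{fibres}
\mu(h\le T,\ k\le R)=\int_{k\le R}\mu_M\{x:\ h(xg)\le T\}\,dg,
\end{equation}
where $g$ varies in $M(\A)\backslash G(\A)$. The domain of integration is compact, so we can take
$g$ in a compact subset of $G(\A)$. By \eqref{unif} it follows that $\mu_M(h\le T)\asymp\Phi(T)$.
Now $M$ is semisimple and $H$ has finite centraliser in $M$. So Proposition \ref{volume} applies
to $H\backslash M$, and it shows that the exponents there are $a,b$.

For $\gamma\in G(K)$, the height $x\mapsto h(x\gamma)$ on $H\backslash M$ has the same type as the
restriction of $h$. So by induction there is $c_\gamma>0$ with
$$\#\{x\in x_0M(K)\gamma:\ h(x)\le T\}\sim c_\gamma\Phi(T).$$
The sets $x_0M(K)\gamma$, for $\gamma\in M(K)\backslash G(K)$, partition $x_0G(K)$. The function $k$
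is constant on each of them, and for any $R$ it is at most $R$ on only finitely many. Hence by
\eqref{tail},
$$\sum_{k(x_0\gamma)\le R}c_\gamma\le\liminf_{T\to\infty}\frac{N_h(T)}{\Phi(T)}
\le\limsup_{T\to\infty}\frac{N_h(T)}{\Phi(T)}\le\sum_{k(x_0\gamma)\le R}c_\gamma+CR^{-at}.$$
Letting $R\to\infty$, we see that $\sum_\gamma c_\gamma$ converges, and that the theorem holds with
$c=\sum_\gamma c_\gamma$.
\end{proof}

In terms of the usual Weil height on projective space, we have the following. Here the stabiliser
need not be connected.

\begin{thm}\label{projective}
Let $G$ act on $\PP^n$ over $K$, and take $p\in\PP^n(K)$. Suppose the identity component $H$ of the
stabiliser of $p$ is a proper semisimple subgroup with finite centraliser. Then there are $c>0$ and
positive rational numbers $a,b$ so that the number of points of $pG(K)$ with Weil height at most $T$
is asymptotic to $cT^a(\log T)^{b-1}$.
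\end{thm}

\begin{proof}
The Veronese embedding of degree $n+1$ raises the height to a power, and after applying it we can
assume that the action comes from a linear representation. As $H$ has no non-trivial characters, it
fixes a $K$-rational vector $\xi$ above $p$. Since $H$ has finite index in its normaliser, the orbit
$\xi G$ is closed by Luna's theorem \cite{Lu}. So $x_0g\mapsto\xi g$ is a finite morphism from $U$ to
affine space, whose image avoids $0$.

Take $X$ so that $x_0g\mapsto(1:\xi g)$ extends to $X\to\PP^{n+1}$. By finiteness, the preimage of the
hyperplane at infinity is the whole boundary. So, with $\|\cdot\|_v$ the maximum norm,
$\prod_v\max(1,\|\xi g\|_v)$ is a positive height with integral $m_\alpha$. The image of $X$ avoids the
point $(1:0)$, so $\|\xi g\|_v/\max(1,\|\xi g\|_v)$ is an admissible factor $u_v$. Thus
$\prod_v\|\xi g\|_v$ is a positive height, and for $g\in G(K)$ it is the Weil height of $pg$. All fibres
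of $x_0G(K)\to pG(K)$ have the same finite size, so Theorem \ref{general} gives the result.
\end{proof}

Finally we turn to the family of torsors. Let $X'$ be any smooth projective equivariant
compactification of $U$. Choose $X$ dominating $X'$, and let $\pi':Y\to X'$ be the resulting map. As in
\cite{LS}, set $\Delta=\sum_D(1-\delta_D)$, where $D$ runs over the prime divisors of $X'$ and
$\delta_D$ is defined from the fibre of $\pi'$ over the generic point of $D$ as in Section 2.

\begin{thm}\label{families}
Let $h$ be the height attached to an adelic metric on the anticanonical bundle of $X'$, and let
$\rho(X')$ be the rank of $\Pic X'$. Then $h$ is balanced, and there are $c,c'>0$ so that
\begin{align*}
\#\{x\in U(K)\cap\pi'(Y(K)):\ h(x)\le T\}&\sim c\,T(\log T)^{\rho(X')-\Delta-1},\\
\#\{x\in U(K)\cap\pi'(Y(\A)):\ h(x)\le T\}&\sim c'\,T(\log T)^{\rho(X')-\Delta-1}.
\end{align*}
\end{thm}

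\begin{proof}
On $U(\A)$ we take $h=\prod_v\|\omega^{-1}\|_v^{-1}$. Its type has $m_\alpha=\kappa_\alpha$ when $D_\alpha$
comes from a boundary divisor of $X'$. When $D_\alpha$ is exceptional we have $m_\alpha>\kappa_\alpha$,
since $X'$ is smooth. So $h$ is positive by Lemma \ref{positive}, $a=1$, and $\crit$ is the set of boundary
divisors of $X'$. Every non-constant regular function on $U$ has a pole along one of these, so $h$ is
balanced. As $G$ and $H$ are connected and semisimple, $U$ has only constant units and $\Pic U$ is finite;
hence $\#\crit=\rho(X')$.

By equivariance, $\pi'$ is smooth over $U$, and each fibre over $U$ is a geometrically irreducible
compactification of the corresponding fibre of $G\to U$. So $\delta_D=1$ when $D$ meets $U$, and
$b=\rho(X')-\Delta$. A smooth irreducible variety with a $K_v$-point has one in every dense open subset.
So $U(K)\cap\pi'(Y(\A))=U(K)\cap\Omega$. By the finiteness of the Tate--Shafarevich set of $H$ \cite{BS},
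this is a finite union of $G(K)$-orbits. Its subset $U(K)\cap\pi'(Y(K))$ is $G(K)$-stable and contains
$x_0$. Any point of $U(K)\cap\Omega$ can serve as base point: its stabiliser is conjugate to $H$ over
$\overline K$, and it gives the same $\Omega$ and $\mu$, and so the same $a$ and $b$. We apply
Theorem \ref{general} to each orbit.
\end{proof}

\smallskip\noindent{\bf Remarks.}
(1) The relation $N_h\sim V_h$ holds for all heights of a given positive type if and only if that type is
balanced. To see the necessity, take $h$ and $M$ as in the proof of Theorem \ref{general}, an infinite place
$v$, and $0<\lambda<1$. Let $u$ be a continuous function on $(M\backslash G)(K_v)$ with values in
$[\lambda,1]$, equal to $\lambda$ at the base point and to 1 outside a compact neighbourhood $O$ of it. Then
$uh$ has the same type as $h$. Counting only the points of $x_0M(K)$ gives
$\lim N_{uh}/\Phi\ge c_1\lambda^{-a}$. On the other hand, take $R$ large in \eqref{tail}, and then $O$ small.
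Integrating over fibres as in \eqref{fibres}, we find that for large $T$ the part of $\{h\le T/\lambda\}$
lying over $O$ has measure at most $\Phi(T)$. So $\lim V_{uh}/\Phi$ is bounded independently of $\lambda$,
and $\lim N_{uh}/V_{uh}$ can be made arbitrarily large.

(2) Take $G=PGL_3$ acting on the space $X'=\PP^5$ of plane conics. The smooth conics with a $K$-point form
one $G(K)$-orbit, with stabiliser $SO_3$, and the boundary is the discriminant hypersurface. For large $v$, a
conic whose discriminant has valuation 1 has a $K_v$-point exactly when the two lines of its reduction are
defined over $\F_v$. So $b=1/2$, and the number of these conics with Weil height at most $B$ is asymptotic to
$cB^6/\sqrt{\log B}$. For $K=\Q$ this is the order of growth found in \cite{GGSW}.

(3) Let $\mathfrak h$ be an absolutely simple Lie algebra of dimension $n$ over $K$. The Lie brackets on $K^n$
that are isomorphic to $\mathfrak h$, taken up to scalars, form one orbit of $PGL_n(K)$. Here $H$ is the adjoint
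group of $\mathfrak h$. It acts absolutely irreducibly, so it has finite centraliser; it preserves the Killing
form, so it is not maximal when $n>3$. Thus Theorem \ref{projective} counts the multiplication tables of
$\mathfrak h$ by height.

(4) Since (C) comes with no rate, we obtain no error terms. We have not compared the constant $c'$ of
Theorem \ref{families} with the one conjectured in \cite{LRS}.

\end{document}
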